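# On a compactness question for smooth embeddings of open manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether an open manifold embeds smoothly in a manifold of the same dimension, given a topological embedding that can be smoothed on every compact subset. We show that the answer is negative in dimension four and positive in all other dimensions. In particular, there is a smooth structure on an open subset of $\mathbb R^4$ such that every compact subset embeds smoothly in $S^4$, while the whole manifold embeds smoothly in no homology $4$-sphere. The obstruction comes from Real Seiberg–Witten theory. We do not settle the special case of exotic $\mathbb R^4$'s.

## 1. Introduction

A smooth open $4$-manifold is called *small* if each of its compact subsets has a neighborhood that embeds smoothly in $S^4$. DeMichelis and Freedman [DF] found uncountably many small exotic $\mathbb R^4$'s, all of them open subsets of the standard $\mathbb R^4$. The following question is open; see for example [E].

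**Question 1.** Does every small exotic $\mathbb R^4$ embed smoothly in $S^4$?

For general open manifolds, embeddability of the compact subsets can fail to be enough for purely topological reasons. This happens already in dimension three, by an example of Kister and McMillan [KM]. The following definition removes such obstructions. Manifolds are connected and without boundary unless a boundary is mentioned.

**Definition 1.1.** Let $U$ and $X$ be smooth $n$-manifolds. A topological embedding $f\colon U\to X$ is *compactly smoothable* if for each compact $K\subset U$ there is a homeomorphism $h$ of $X$, isotopic to the identity, such that $h\circ f$ is a smooth embedding near $K$.

**Question 2** (Compactness question)**.** If $U$ has a compactly smoothable embedding in $X$, does $U$ embed smoothly in $X$?

Any two equally oriented, bicollared embeddings of a topological $4$-ball in $S^4$ are ambient isotopic, by the Schoenflies theorem and Quinn's annulus theorem [FQ]. Hence Question 1 is exactly the case of Question 2 where $X=S^4$ and $U$ is homeomorphic to $\mathbb R^4$.

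We answer Question 2 in every dimension. This falls short of Question 1, since our four-dimensional examples are not contractible. The main result is the negative answer in dimension four.

**Theorem 1.2** (cf. Theorem 3.3)**.** *There is a smooth open $4$-manifold $U$ with the following properties.*

1. *$U$ is an increasing union of smooth copies of the tubular neighborhood of a standard $\mathbb{RP}^2\subset S^4$, and it is homotopy equivalent to $\mathbb{RP}^2$.*
2. *$U$ has a compactly smoothable embedding in $S^4$. In particular, it is small and homeomorphic to an open subset of $\mathbb R^4$.*
3. *$U$ does not embed smoothly in any integral homology $4$-sphere.*

The same construction gives a simply connected counterexample with $X=\mathbb{CP}^2$ (Theorem 3.4). We know of no earlier example of a small $4$-manifold that embeds in $S^4$ topologically but not smoothly.

Here is the idea. An embedding of an open manifold is a compatible sequence of embeddings of its compact pieces. A nonzero integer invariant of such embeddings therefore gives a nonzero element of an inverse limit. We arrange for the inverse system to be
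$$\mathbb Z\xleftarrow{\ \times3\ }\mathbb Z\xleftarrow{\ \times 3\ }\mathbb Z\xleftarrow{\ \times 3\ }\cdots,$$
which has nonzero compatible sequences of every finite length but none of infinite length.

The integer is Miyazawa's Real Seiberg–Witten degree of a surface [M]. He found a $2$-knot $G$ such that connected sum with $G$ triples the degree. By a theorem of Conway, Orson and Powell [COP], this sum does not change the topological isotopy class of a standard $\mathbb{RP}^2$. These two results are the deep inputs of the paper. We use the second to build a homeomorphism of $S^4$ that maps a neighborhood of $\mathbb{RP}^2$ smoothly into itself and ties a copy of $G$ into its core. The basin of this neighborhood inherits a smooth structure, in which the core has arbitrarily many summands $G$.

Obstructing an embedding by forcing unbounded complexity on a fixed compact subset goes back to the three-dimensional examples [KM]. In our examples this complexity is invisible topologically. The second result shows that this is special to dimension four.

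**Theorem 1.3** (cf. Theorem 4.1)**.** *Question 2 has a positive answer for every $n\neq4$.*

This is a short consequence of classical smoothing theory.

Section 2 recalls the Real degree and extends its definition to all the surfaces that a hypothetical embedding could produce. Section 3 contains the counterexamples, and Section 4 treats the remaining dimensions.

## 2. Preliminaries

Let $S$ be a connected smooth surface in an oriented $4$-manifold, and let $G\subset S^4$ be a $2$-knot. We write $S\#G$ for the surface obtained by replacing a trivial disk of $S$, inside a $4$-ball, with the knotted disk of $G$. None of what follows depends on how the two disks are oriented.

### 2.1. The Real degree

Let $M$ be a closed oriented smooth $4$-manifold with $b_1(M)=0$. Let $\iota$ be an orientation-preserving involution whose fixed set is a nonempty surface, and fix an invariant metric.

A *Real structure* on a spin$^c$ structure $\mathfrak s$ is an antilinear isometry $I$ of the spinor bundle that covers $\iota$, is compatible with Clifford multiplication, and satisfies $I^2=1$. Since $H^1(M;\mathbb Z)=0$, it is unique up to isomorphism if it exists [L, Section 3.1]. Write $H^+(M)^{-\iota}$ for the space of anti-invariant self-dual harmonic forms, and $\widetilde{\mathbb R}$ for the sign representation of $\{\pm1\}$.

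The $I$-invariant Seiberg–Witten equations were introduced by Tian and Wang [TW]. We need the following properties of their Bauer–Furuta invariant. Part (1) is the construction of [KMT, Section 3], as recalled in [M, Section 2]. Part (2) is the gluing theorem of [M, Section 2], applied along $S^3$. See also [B].

**Theorem 2.1** ([KMT], [M])**.** *Suppose that $\mathfrak s$ has a Real structure and that*
$$H^+(M)^{-\iota}=0,\qquad c_1(\mathfrak s)^2=\sigma(M).\tag{2.1}$$

1. *Finite-dimensional approximation of the $I$-invariant Seiberg–Witten map gives a pointed $\{\pm1\}$-equivariant map*
$$\Psi\colon(\mathbb R^a\oplus\widetilde{\mathbb R}^b)^+\to(\mathbb R^a\oplus\widetilde{\mathbb R}^b)^+,\qquad a\ge 1,$$
*which restricts to a homotopy equivalence of the fixed sphere $(\mathbb R^a)^+$. The number $d(M,\iota,\mathfrak s)=|\deg\Psi|$ is invariant under orientation-preserving equivariant diffeomorphisms.*
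2. *For two such triples, the equivariant connected sum at fixed points satisfies*
$$d(M_1\#M_2,\iota_1\#\iota_2,\mathfrak s_1\#\mathfrak s_2)=d(M_1,\iota_1,\mathfrak s_1)\,d(M_2,\iota_2,\mathfrak s_2).$$

The next two facts are known (cf. [B], [M]). We include the short proofs.

**Lemma 2.2.** *The number $d(M,\iota,\mathfrak s)$ is odd.*

*Proof.* Take $\Psi$ to be equivariantly cellular. The cells outside the fixed sphere are permuted freely in pairs, so their total contribution to the Lefschetz number is even. Hence $\Psi$ and its restriction to the fixed sphere have the same Lefschetz number modulo $2$. They therefore have the same degree modulo $2$, and the restriction has degree $\pm1$. ∎

**Lemma 2.3.** *If $\iota^*\mathfrak s\cong\bar{\mathfrak s}$, then $\mathfrak s$ has a Real structure.*

*Proof.* The isomorphism gives an antilinear isometry $I$ that covers $\iota$ and is compatible with Clifford multiplication. Its square is multiplication by a function $u\colon M\to U(1)$. As $I$ commutes with $I^2$, we have $u\circ\iota=\bar u$.

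Since $H^1(M;\mathbb Z)=0$, we may write $u=e^{i\theta}$. Then $\theta+\theta\circ\iota$ is a constant in $2\pi\mathbb Z$. For $I'=e^{-i\theta/2}I$ we obtain
$$(I')^2=e^{i(\theta+\theta\circ\iota)/2}=\pm1 .$$

We compute the sign at a fixed point. There $d\iota$ is rotation by $\pi$ in the normal plane; let $e_1,e_2$ be an orthonormal basis of that plane. So $I'$ is a unit multiple of $e_1e_2J$, where $J$ is the quaternionic structure commuting with Clifford multiplication. Its square is $(e_1e_2)^2J^2=1$. ∎

### 2.2. An invariant of surfaces

We have no control over the complement of a hypothetical embedding. We must therefore allow surfaces whose double branched covers have torsion in homology.

**Definition 2.4.** A pair $(Z,S)$, consisting of a closed oriented smooth $4$-manifold and a smooth surface in it, is *admissible* in either of the following cases.

- **(a)** $Z$ is an integral homology sphere, and $S\cong\mathbb{RP}^2$ has normal Euler number $2$.
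- **(b)** $H_1(Z;\mathbb Z)=0$, the intersection form of $Z$ is $\langle1\rangle$, and $S\cong S^2$ has normal Euler number $4$.

In case (b), $S$ represents twice a generator of $H_2(Z;\mathbb Z)$. In both cases duality gives $H_1(Z-S;\mathbb Z)=\mathbb Z/2$, generated by a meridian $\mu$. So there is a unique double cover $p\colon M\to Z$ branched along $S$. Let $\iota$ be its deck transformation, and put
$$\mathcal S(Z,S)=\{\mathfrak s\in\mathrm{Spin}^c(M)\mid \iota^*c_1(\mathfrak s)=-c_1(\mathfrak s),\ \ c_1(\mathfrak s)^2=\sigma(M)\}.$$

**Lemma 2.5.** *For an admissible pair, $b_1(M)=0$ and $H^+(M)^{-\iota}=0$. The set $\mathcal S(Z,S)$ is finite and nonempty, and each of its elements has a Real structure.*

*Proof.* The group $\Gamma=\pi_1(Z-S)/\langle\!\langle\mu^2\rangle\!\rangle$ has abelianization $\mathbb Z/2$ and contains $N=\pi_1(M)$ with index two. The quotient $\Gamma/N^2[N,N]$ is a finite $2$-group with abelianization $\mathbb Z/2$, so it has order two. Thus $H_1(M;\mathbb F_2)=0$.

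It follows that $b_1(M)=0$ and that $H^2(M;\mathbb Z)$ has no $2$-torsion. Spin$^c$ structures are then determined by $c_1$. Hence Lemma 2.3 applies to every element of $\mathcal S(Z,S)$.

The standard formulas for a double branched cover read
$$\chi(M)=2\chi(Z)-\chi(S),\qquad\sigma(M)=2\sigma(Z)-\tfrac12\,S\cdot S.$$
They give $(b_2,\sigma)=(1,-1)$ in case (a) and $(b_2,\sigma)=(2,0)$ in case (b). The invariant part of $H^2(M;\mathbb R)$ is $p^*H^2(Z;\mathbb R)$. In both cases the anti-invariant part is therefore negative definite of rank one. This proves that $H^+(M)^{-\iota}=0$ and that $\mathcal S(Z,S)$ is finite.

It remains to find an element of $\mathcal S(Z,S)$.

In case (a), let $c\in H^2(M;\mathbb Z)$ be a generator modulo torsion. Then $c^2=-1$, and $c$ reduces to $w_2(M)$. By the transfer, $1+\iota^*$ factors through $H^2(Z;\mathbb Z)=0$, so $\iota^*c=-c$. The spin$^c$ structure with $c_1=c$ lies in $\mathcal S(Z,S)$.

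In case (b), the pullback of a generator of $H^2(Z;\mathbb Z)$ has square $2$. The form $\langle1\rangle\oplus\langle-1\rangle$ has no vector of square $2$, so the intersection form of $M$ is even. As $H_1(M;\mathbb F_2)=0$, the manifold $M$ is spin. The spin$^c$ structure with $c_1=0$ lies in $\mathcal S(Z,S)$. ∎

By Lemmas 2.2 and 2.5,
$$\delta(Z,S)=\max\{d(M,\iota,\mathfrak s)\mid\mathfrak s\in\mathcal S(Z,S)\}$$
is a *positive* integer for every admissible pair. It depends only on the oriented diffeomorphism type of the pair.

### 2.3. Miyazawa's 2-knot

From now on, $G$ is the $1$-roll spin of the $(-2,3,7)$-pretzel knot. Let $P\subset S^4$ be the standard $\mathbb{RP}^2$ with normal Euler number $2$, and let $C\subset\mathbb{CP}^2$ be a smooth conic.

**Theorem 2.6** ([M], [COP], [CO])**.**

1. *The double cover of $S^4$ branched along $G$ is a homotopy sphere, and its unique spin$^c$ structure has $d=3$.*
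2. *$P\#G$ is topologically ambient isotopic to $P$.*
3. *$C\#G$ is topologically ambient isotopic to $C$.*

Parts (1) and (2) are proved in [M], the second by means of [COP]. For (3), Miyazawa shows that $\pi_1(\mathbb{CP}^2-C\#G)=\mathbb Z/2$. Conway and Orson [CO] show that homologous locally flat spheres in $\mathbb{CP}^2$ with this knot group are ambient isotopic.

**Proposition 2.7.** *If $(Z,S)$ is admissible, then so is $(Z,S\#G)$, and*
$$\delta(Z,S\#G)=3\,\delta(Z,S).$$

*Proof.* Connected sum with a $2$-knot changes neither the abstract surface nor its normal Euler number. The new branched cover is the equivariant connected sum of $M$ with the homotopy sphere of Theorem 2.6(1). This identifies $\mathcal S(Z,S\#G)$ with $\mathcal S(Z,S)$. By Theorem 2.1(2), each degree is multiplied by $3$. ∎

## 3. Negative answers to the compactness question

We first turn a topological isotopy between $F$ and $F\#G$ into a homeomorphism that can be iterated.

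**Lemma 3.1.** *Let $F$ be a closed connected smooth surface in a closed oriented smooth $4$-manifold $X$, with closed tubular neighborhood $D$. Form $F'=F\#G$ inside a ball in $\operatorname{int}D$. Suppose that $F'$ is topologically ambient isotopic to $F$ in $X$. Then there is a homeomorphism $g$ of $X$, isotopic to the identity, such that*

1. *$g(F)=F'$;*
2. *$g|_D$ is a smooth embedding of $D$ into $\operatorname{int}D$.*

*Proof.* Let $D'\subset\operatorname{int}D$ be a smooth closed tubular neighborhood of $F'$. Choose a homeomorphism $g_0$, isotopic to the identity, with $g_0(F)=F'$.

Both $g_0(D)$ and $D'$ are disk bundles of extendable normal bundles of $F'$. Such normal bundles are unique up to ambient isotopy [FQ, Section 9.3]. After an isotopy, we may therefore assume that $g_0$ restricts to a continuous isomorphism $\beta_0\colon D\to D'$ of $O(2)$-disk bundles.

Every homeomorphism of closed smooth surfaces is isotopic to a diffeomorphism. By the covering homotopy property, we can deform $\beta_0$ through bundle isomorphisms until it covers a diffeomorphism. By smooth approximation, we can deform it further to a smooth bundle isomorphism. Call the resulting path $\beta_t$, $t\in[0,1]$.

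The maps $\beta_0^{-1}\beta_t$ form an isotopy of $D$ starting at the identity. Using an outer collar of $\partial D$, extend it to an isotopy $\alpha_t$ of $X$ with $\alpha_0=\mathrm{id}$. Then $g=g_0\alpha_1$ restricts to $\beta_1$ on $D$, and so it has both properties. ∎

**Proposition 3.2.** *Under the hypotheses of Lemma 3.1, there is an oriented smooth open $4$-manifold $U$, exhausted by compact submanifolds $U_0\subset U_1\subset\cdots$ containing surfaces $F_k\subset U_k$, such that:*

1. *$(U_k,F_k)$ is diffeomorphic to $(D,F)$, preserving orientation;*
2. *$F_k=F_{k+1}\#G$, the sum being formed in a smooth ball in $U_{k+1}$;*
3. *$U$ is homotopy equivalent to $F$;*
4. *$U$ has a compactly smoothable embedding in $X$.*

*Proof.* With $g$ as in Lemma 3.1, set
$$U_k=g^{-k}(D),\qquad F_k=g^{-k}(F),\qquad U=\bigcup_{k\ge0}U_k .$$
Since $g(D)\subset\operatorname{int}D$, we have $U_k\subset\operatorname{int}U_{k+1}$. Thus $U$ is a connected, noncompact, open subset of $X$.

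We give $U$ a new smooth structure by declaring each homeomorphism
$$\varphi_k=g^k\colon\operatorname{int}U_k\to\operatorname{int}D$$
to be a diffeomorphism. For $l\ge k$, the transition map $\varphi_l\varphi_k^{-1}$ is the $(l-k)$-th iterate of $g|_{\operatorname{int}D}$. This is an orientation-preserving smooth embedding, so the smooth structure and orientation are well defined.

The map $\varphi_{k+1}$ sends $(U_k,F_k)$ to $(g(D),g(F))$. As $g|_D$ is a smooth embedding, this proves (1). The same map sends $F_{k+1}$ to $F$ and $F_k$ to $F\#G$, which proves (2).

The knotted disk of $F'$ is homotopic, relative to its boundary, to the disk of $F$ that it replaces. So $F'\hookrightarrow D$ is a homotopy equivalence. Hence so is each inclusion $U_k\hookrightarrow U_{k+1}$, and (3) follows.

Finally, let $f\colon U\to X$ be the inclusion. Any compact subset of $U$ lies in some $\operatorname{int}U_k$. There $g^k\circ f=\varphi_k$ is a smooth embedding, and $g^k$ is isotopic to the identity. This proves (4). ∎

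We can now prove the main theorem.

**Theorem 3.3.** *Let $U$ be the manifold of Proposition 3.2 for $(X,F)=(S^4,P)$. Then $U$ has a compactly smoothable embedding in $S^4$, but no smooth embedding in any integral homology $4$-sphere.*

*Proof.* Proposition 3.2 applies by Theorem 2.6(2), and it gives the first assertion.

Suppose that $e\colon U\to Z$ is a smooth embedding in an integral homology $4$-sphere. Orient $Z$ so that $e$ preserves orientation. By Proposition 3.2(1), each $S_k=e(F_k)$ is a projective plane with normal Euler number $2$. So $(Z,S_k)$ is admissible, and $n_k=\delta(Z,S_k)$ is a positive integer.

By Proposition 3.2(2), we have $S_k=S_{k+1}\#G$. Proposition 2.7 then gives $n_k=3n_{k+1}$. Thus
$$n_0=3^kn_k\ge3^k\qquad\text{for all }k,$$
which is impossible. ∎

Since $U$ is noncompact, its topological embedding in $S^4$ misses a point. Together with Proposition 3.2, this completes the proof of Theorem 1.2.

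The failure of compactness does not require $U$ to have nontrivial fundamental group.

**Theorem 3.4.** *There is a smooth open $4$-manifold $V$, homotopy equivalent to $S^2$, with a compactly smoothable embedding in $\mathbb{CP}^2$. It has no smooth embedding in any closed $4$-manifold with the integral homology of $\mathbb{CP}^2$.*

*Proof.* By Theorem 2.6(3), Proposition 3.2 applies to $(\mathbb{CP}^2,C)$. Let $V$ be the resulting manifold.

Suppose that $e\colon V\to Z$ is a smooth embedding, where $Z$ has the integral homology of $\mathbb{CP}^2$. Orient $Z$ so that $e$ preserves orientation. Each sphere $e(F_k)$ has self-intersection $4$, so the intersection form of $Z$ is $\langle1\rangle$. Hence all the pairs $(Z,e(F_k))$ are admissible. As before, Proposition 2.7 gives $\delta(Z,e(F_0))\ge3^k$ for every $k$, a contradiction. ∎

**Remark 3.5.** The manifolds of Proposition 3.2 have $H_2(U;\mathbb F_2)\neq0$, so the construction never produces an exotic $\mathbb R^4$. A smooth embedding of the manifold of Theorem 3.3 in some small exotic $\mathbb R^4$ would answer Question 1 negatively. We do not know whether such an embedding exists.

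## 4. Positive answers to the compactness question

Outside dimension four, the obstructions to smoothing on a compact set lie in finite groups. Unbounded divisibility of the kind used above therefore cannot occur.

**Theorem 4.1.** *Let $f\colon U\to X$ be a compactly smoothable embedding of smooth $n$-manifolds, with $n\ne4$. Then $U$ is diffeomorphic to the open submanifold $f(U)$ of $X$.*

*Proof.* The image $f(U)$ is open by invariance of domain. For $n\le3$, homeomorphic smooth manifolds are diffeomorphic. So assume $n\ge5$.

We use the classification theorem of Kirby and Siebenmann [KS, Essays I and IV]. It gives a bijection between concordance classes of smooth structures on $U$ and the set $[U,\mathrm{TOP}/O]$. The bijection sends the given structure to $0$ and commutes with restriction to open subsets. Moreover, concordant structures are diffeomorphic. Let $\xi\in[U,\mathrm{TOP}/O]$ be the class of the structure pulled back from $X$ by $f$. It suffices to prove that $\xi=0$.

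Exhaust $U$ by compact codimension zero submanifolds $K_i$. Fix $i$, and choose an isotopy $h_t$ of $X$ with $h_0=\mathrm{id}$ such that $h_1f$ is a smooth embedding on an open set $W\supset K_i$. Pull back the smooth structure of $X\times[0,1]$ by the open embedding
$$W\times[0,1]\to X\times[0,1],\qquad(x,t)\mapsto(h_tf(x),t).$$
This gives a concordance between the two structures on $W$. Hence $\xi|_{K_i}=0$ for all $i$.

The space $\mathrm{TOP}/O$ is an infinite loop space, so there is a Milnor exact sequence
$$0\to{\varprojlim}^1\,[K_i,\Omega(\mathrm{TOP}/O)]\to[U,\mathrm{TOP}/O]\to\varprojlim\,[K_i,\mathrm{TOP}/O]\to0 .$$
All homotopy groups of $\mathrm{TOP}/O$ are finite, by [KeM] and [KS], and each $K_i$ is a finite complex. The groups $[K_i,\Omega(\mathrm{TOP}/O)]$ are therefore finite, and their $\varprojlim^1$ vanishes. It follows that $\xi=0$. ∎

**Remark 4.2.** Let $f\colon U\to S^4$ be the embedding of Theorem 3.3. Then $f\times\mathrm{id}\colon U\times\mathbb R\to S^4\times\mathbb R$ is compactly smoothable. By Theorem 4.1, $U\times\mathbb R$ is diffeomorphic to an open subset of $S^4\times\mathbb R\subset\mathbb R^5$. So the obstruction of Section 3 disappears after taking the product with a line.
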